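\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
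\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{The intersection cohomology of Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the intersection cohomology of the Coulomb branch of any connected reductive group and any representation through the irreducible components of the fibres of its integrable system.
The formula gives the weight polynomial in all cases and the Betti numbers in the conical case.
For groups with torsion-free fundamental group and enough matter, the answer is the Weyl-invariant part of a reduced Orlik-Terao algebra.
From this we deduce an equality predicted by symplectic duality.
\end{abstract}

\maketitle

\section{Introduction}
The Coulomb branch $\M=\M(G,N)$ is the affine symplectic variety that Braverman, Finkelberg, and Nakajima \cite{BFN18} attach to a connected complex reductive group $G$ and a representation $N$.
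Its intersection cohomology has been computed one family at a time.

For a torus acting faithfully, $\M$ is a hypertoric variety.
Proudfoot and Webster \cite{PW07} found its Betti numbers, and Braden and Proudfoot \cite{BP09} identified $\IH^\bullet(\M)$ with a reduced Orlik-Terao algebra.
For the root system of type $A$, Pagaria \cite{Pag23} wrote the character of the symmetric group as a sum over flats of Lie characters times exterior algebras.
This settled a conjecture of Moseley, Proudfoot, and Young \cite{MPY17}, whose version for all graphs was later proved in \cite{CP25}.
Among nonabelian theories, Dynkin quivers give slices in affine Grassmannians \cite{BFN19}, where the answer is Lusztig's $q$-analogue of weight multiplicity \cite{Lus83}.
Jin \cite{Jin24} treated $N=0$ for simply connected $G$.
Symplectic duality predicts that $\IH^\bullet(\M)$ is related to the topology of the Higgs branch \cite{BLPW16,Pro14,Nak15}, which is one reason to ask for the general case.

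\begin{problem}
Compute $\IH^\bullet(\M(G,N))$, with the action of the symmetries of $(G,N)$, for an arbitrary pair $(G,N)$.
\end{problem}

We reduce this problem to a count of irreducible components.
Let $\pi\colon \M\to\ft/W$ be the integrable system, and let $\cL$ be the set of flats of the arrangement in $\ft$ defined by the roots of $G$ and the weights of $N$.
The stabilizer in $W$ of a flat $F$ permutes the components of the fibre of $\pi$ over a general point of $F$.
Let $n_F(w)$ be the number of components fixed by $w$, and let $c_F(w)$ be the M\"obius transform of these numbers on the poset $\cL^w$ of $w$-stable flats.
Our main result (Theorem~\ref{thm:main}) says that the weight polynomial of $\IH^\bullet(\M)$ is
\begin{equation}\label{eq:intro}
\frac{1}{|W|}\sum_{w\in W}\ \sum_{F\in\cL^w} c_F(w)\, q^{\codim F}\det(1-qw\mid F)
\end{equation}
for every $(G,N)$.
If $\M$ is conical, then its odd intersection cohomology vanishes and \eqref{eq:intro} equals $\sum_i \dim\IH^{2i}(\M)\,q^i$.

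Two obstacles prevent the known methods from applying.
First, a general Coulomb branch has no symplectic resolution and no known modular description.
The geometric constructions that are available \cite{BF23,Web26} do not come with a count of points.
Second, a recursion on flats in the manner of \cite{PW07,Pag23} needs a bound on weights at every step.
The local models of $\pi$ are Coulomb branches of Levi subgroups, and they are usually not conical even when $\M$ is, so purity does not supply that bound.

For the first obstacle, we show that the fibres of $\pi$ are isotropic in every symplectic leaf.
The leading term of their contribution therefore counts components (Proposition~\ref{prop:leading}).
For the second, we exhibit any Coulomb branch as a local model inside a conical one, by adding two adjoint representations with a mass parameter.
A level set of the mass satisfies the required bound (Lemma~\ref{lem:weights}), and this determines all the lower terms.
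The outcome resembles Ng\^o's support theorem \cite{Ngo10}, in which the components of the fibres control a direct image, although $\pi$ is not proper.
Components of central fibres are also used to compute the intersection cohomology of Uhlenbeck spaces in \cite{BFG06}.

In the last section we evaluate \eqref{eq:intro} when $\pi_1(G)$ is torsion free and the matter is \emph{abundant}.
The latter condition holds for $N^{\oplus k}$, whatever $N$ is, once $k$ exceeds the number of roots.
We obtain a closed formula, which identifies $\IH^\bullet(\M)$ with the $W$-invariants of a reduced Orlik-Terao algebra (Theorem~\ref{thm:abundant}).
For $k$ large we then compare with the Higgs branch (Corollary~\ref{cor:duality}).
For other nonabelian theories we do not give a combinatorial rule for the numbers $n_F(w)$; see Remark~\ref{rem:final}.

\section{Definitions}
We work over $\C$, and topological invariants have rational coefficients.
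Fix a maximal torus $T\subset G$, with Lie algebra $\ft$ of dimension $r$, dual torus $T^\vee$, roots $\Phi$ and Weyl group $W$.
Put $\Theta(G)=\Hom(\pi_1(G),\C^\times)\subset T^\vee$ and
\[\cR(G,N)=\{[g,s]\in G((z))\times^{G[[z]]}N[[z]] \mid gs\in N[[z]]\}.\]

\begin{definition}
The \emph{Coulomb branch} is $\M(G,N)=\Spec A$, where $A=H_*^{G[[z]]}(\cR(G,N);\C)$ is the convolution algebra of \cite{BFN18}.
The pair $(G,N)$ is \emph{conical} if every nonzero cocharacter $\lambda$ of $T$ satisfies
\[\Delta(\lambda):=\sum_{\chi}|\chi(\lambda)|-\sum_{\alpha\in\Phi}|\alpha(\lambda)|>0,\]
where $\chi$ runs over the weights of $N$ with multiplicity.
\end{definition}

\begin{theorem}[{\cite[Sections 2--6]{BFN18}}]\label{thm:BFN}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $\M$ is a normal irreducible Poisson variety of dimension $2r$, and $A$ is free over $\C[\ft]^W$.
The general fibre of the resulting flat map $\pi\colon\M\to\ft/W$ is a Lagrangian copy of $T^\vee$ in the smooth locus.
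\item Localization and pull-back to the zero section embed the algebra $\widetilde A=A\otimes_{\C[\ft]^W}\C[\ft]=H^T_*(\cR(G,N))$ in $\C(\ft)\otimes\C[T^\vee]$.
The embedding is $W$-equivariant and its image is stable under translation by $\Theta(G)$.
\item $\M$ takes products of pairs to products, and $\M(T,0)=\ft\times T^\vee$.
If $G\to G'$ is an isogeny and $N$ is a representation of $G'$, then $\M(G,N)$ is the quotient of $\M(G',N)$ by the finite kernel of $\Theta(G')\to\Theta(G)$.
\item For a character $\nu$ of $G$, the corresponding one-parameter subgroup of $\Theta(G)$ acts on $\M$ with moment map $\mathrm{d}\nu\circ\pi$.
\item If $(G,N)$ is conical, then $\C^\times$ acts on $\M$, commuting with $\Theta(G)$ and contracting $\M$ to a point.
Linear forms on $\ft$ have degree $2$ for this action.
\end{enumerate}
\end{theorem}

Moreover $\M$ has symplectic singularities \cite{Bel23}, and hence finitely many symplectic leaves \cite[Theorem 2.3]{Kal06}.
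We write $\widetilde\M=\Spec\widetilde A=\M\times_{\ft/W}\ft$, so that $\M=\widetilde\M/W$.

\begin{definition}
Let $\operatorname{Aut}(G,N)$ be the group of automorphisms of the root datum of $G$ that preserve the multiset of weights of $N$.
A \emph{symmetry} of $(G,N)$ is an element of finite order in $\Theta(G)\rtimes\operatorname{Aut}(G,N)$.
\end{definition}

An element of $\operatorname{Aut}(G,N)$ lifts to an automorphism of the triple $(G,T,N)$.
Hence the action of a symmetry $\gamma$ on $\ft\times T^\vee$ preserves $\widetilde A$.
Since $\gamma$ normalizes $W$, it acts on $\M$, and $\gamma w$ is a symmetry for every $w\in W$.

A \emph{flat} is an intersection of kernels of roots and weights in $\ft$; the space $\ft$ itself is a flat.
We denote by $\cL$ the set of flats, by $\cL^\gamma$ the $\gamma$-stable ones, and by $F_0$ the smallest one.
For $F\in\cL$ we use the following notation:
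\begin{itemize}
\item $F^\circ$ is the complement in $F$ of all smaller flats;
\item $G_F$ is the centralizer of $F$, with Weyl group $W_F$;
\item $N_F\subset N$ is the subspace annihilated by $F$;
\item $L_F$ is the fibre over $0$ of $\M(G_F,N_F)\to\ft/W_F$.
\end{itemize}
The flats of $(G_F,N_F)$ are the flats of $(G,N)$ that contain $F$.
A symmetry of $(G,N)$ that stabilizes $F$ is a symmetry of $(G_F,N_F)$.

\begin{definition}
For $F\in\cL^\gamma$, let $n_F(\gamma)$ be the number of irreducible components of $L_F$ fixed by $\gamma$.
The integers $c_F(\gamma)$ are defined by
\[ n_F(\gamma)=\sum_{F'\in\cL^\gamma,\ F'\supseteq F}c_{F'}(\gamma).\]
\end{definition}

The intersection complex $\IC$ is normalized to be $\Q$ on the smooth locus.
It is pure of weight $0$ as a complex of mixed Hodge modules \cite{Sai90}.
Let $\gamma$ be an automorphism of finite order of a variety $V$, and let $K$ be a $\gamma$-equivariant complex of mixed Hodge modules on $V$.
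Writing $\gr_j$ for the part of weight $j$, we set
\begin{align*}
E(V,K;\gamma)&=\sum_{i,j}(-1)^i\tr(\gamma\mid\gr_jH^i_c(V,K))\,q^{j/2},\\
P(V;\gamma)&=\sum_{i,j}(-1)^i\tr(\gamma\mid\gr_j\IH^i(V))\,q^{j/2}.
\end{align*}
We omit $K$ when it is the constant sheaf.
The invariant $E$ is additive over stratifications, and strata that are moved by $\gamma$ contribute zero.
Poincar\'e duality gives $P(V;\gamma)(q)=q^{\dim V}E(V,\IC;\gamma)(q^{-1})$.

We need two standard facts on weights.
If $K$ is a restriction of an intersection complex, then $H^i_c(V,K)$ has weights at most $i$.
If $\C^\times$ contracts an affine variety $V$ to a point $o$, and $K$ is equivariant and pure of weight $0$, then $H^i(V,K)=H^i(K_o)$ is pure of weight $i$.
In particular, for a conical pair $\IH^i(\M)$ is pure of weight $i$, and if $r>0$ it vanishes for $i\geq 2r$.

\section{The fibres of the integrable system}
In this section we describe $\pi$ along a flat and find the leading term of
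\[ e_F(\gamma):=E(L_F,\IC_{\M(G_F,N_F)};\gamma),\qquad F\in\cL^\gamma.\]
The first lemma is an equivariant form of the localization argument in \cite[Section 5]{BFN18}.

\begin{lemma}\label{lem:local}
For $F\in\cL^\gamma$, the preimage of $F^\circ$ in $\widetilde\M$ is $\gamma$-equivariantly isomorphic to $F^\circ\times L_F$.
This isomorphism identifies the pull-back of $\IC_\M$ with the pull-back of $\IC_{\M(G_F,N_F)}|_{L_F}$.
\end{lemma}
\begin{proof}
For $y\in\ft$, let $G_y$ be its centralizer and $N^y$ its kernel on $N$.
Push-forward and pull-back give maps
\[ H^T_*(\cR(G,N))\longleftarrow H^T_*(\cR(G_y,N))\longrightarrow H^T_*(\cR(G_y,N^y))\]
that commute with the embeddings of Theorem~\ref{thm:BFN}(b).
The left map is an isomorphism after localizing at $y$, because both spaces have $y$-fixed locus $\cR(G_y,N^y)$.
The same holds for the right map.
Indeed, filter both sides by the orbits in the affine Grassmannian of $G_y$.
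On each graded piece the map multiplies by the Euler class of a vector bundle whose $T$-weights are weights of $N/N^y$, and these do not vanish at $y$.
So the localization of $\widetilde A$ at $y$, as a subring of $\C(\ft)\otimes\C[T^\vee]$, depends only on $(G_y,N^y)$.

Let $U\subset\ft$ be the complement of the hyperplanes that do not contain $F$, so that $U\cap F=F^\circ$.
By the above, $\widetilde\M(G,N)$ and $\widetilde\M(G_F,N_F)$ coincide over $U$, together with the action of $\gamma$.
The two intersection complexes have the same pull-back there, since $U/W_F\to\ft/W$ is \'etale.

The subtorus of $T$ with Lie algebra $F$ acts trivially on $\cR(G_F,N_F)$.
Thus the algebra $\widetilde A$ of $(G_F,N_F)$ is spanned over $\C[\ft]$ by elements of $\C(\ft/F)\otimes\C[T^\vee]$, and it is stable under translation by $F$.
These translations commute with $W_F$, so the vector group $F$ acts on $\M(G_F,N_F)$ and preserves $\IC$.
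The action map identifies $F\times L_F$ with the preimage of $F$.
\end{proof}

The next statement is an affine analogue of a theorem of Matsushita \cite{Mat00}.

\begin{lemma}\label{lem:isotropic}
If $S\subset\M$ is a symplectic leaf of dimension $2s$, then $\dim(\pi^{-1}(0)\cap S)\leq s$.
\end{lemma}
\begin{proof}
We may assume $r>0$.
Symplectic singularities are klt, so by \cite{Keb13} the symplectic form $\omega$ has a functorial pull-back to every smooth variety mapping to $\M$.
Its pull-back to $S$ is the symplectic form of $S$, because the two agree on a dense open set \cite[proof of Theorem 2.5]{Kal06}.

Take a general line through the origin of $\ft/W\cong\C^r$, with coordinate $x$.
Its preimage in $\M$ is irreducible by flatness.
Let $V$ be a resolution of this preimage such that the components of $\{x=0\}$ are smooth.
The general fibre of $x$ is Lagrangian, so $\omega\wedge\mathrm{d}x=0$ on $V$.
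Near a general point of a component $D$ of $\{x=0\}$ we can write $x=u^k$, where $u$ is a local analytic equation of $D$.
Then $\omega\wedge\mathrm{d}u=0$, and so $\omega|_D=0$.

Every component of $\pi^{-1}(0)\cap S$ is dominated by a smooth locally closed subvariety of some $D$.
By functoriality it is isotropic in $S$.
\end{proof}

\begin{proposition}\label{prop:leading}
We have $e_F(\gamma)=n_F(\gamma)q^r+(\text{terms of lower degree})$.
\end{proposition}
\begin{proof}
Replacing $(G,N)$ by $(G_F,N_F)$, we may assume $L_F=\pi^{-1}(0)$.
By flatness all its components have dimension $r$, and by Lemma~\ref{lem:isotropic} they all meet the smooth locus of $\M$.
The part of $L_F$ in the smooth locus therefore contributes $n_F(\gamma)q^r$ plus lower terms.

Let $S$ be a leaf of dimension $2s<2r$.
Hamiltonian flows are local analytic automorphisms of $\M$ that connect any two points of $S$, so the stalks of $\IC$ along $S$ are all isomorphic.
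By the support condition they vanish in degrees $\geq 2r-2s$.
Lemma~\ref{lem:isotropic} now gives $H^i_c(L_F\cap S,\IC)=0$ for $i\geq 2r$.
Hence the singular locus contributes only weights smaller than $2r$.
\end{proof}

\section{Proof of the formula}
We show that the leading terms determine everything else.
For $F\in\cL^\gamma$ put
\begin{align*}
\varphi_F(\gamma)&=\sum_{F'\in\cL^\gamma,\ F'\supseteq F}c_{F'}(\gamma)\,q^{\codim F'}\det(q-\gamma\mid F'),\\
\delta_F(\gamma)&=e_F(\gamma)-\frac{1}{|W_F|}\sum_{u\in W_F}\varphi_F(\gamma u).
\end{align*}
Write $\delta(G,N;\gamma)=\delta_{F_0}(\gamma)$, so that $\delta_F(\gamma)=\delta(G_F,N_F;\gamma)$.
The group $W_F$ acts trivially on $L_F$, so $e_F$, $n_F$ and $\delta_F$ are constant on the coset $\gamma W_F$.
The polynomial $\varphi_F(\gamma)$ has degree at most $r$, and its coefficient of $q^r$ is $n_F(\gamma)$.
Proposition~\ref{prop:leading} thus gives
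\begin{equation}\label{eq:degree}
\deg\delta_F(\gamma)<r.
\end{equation}
Our aim is to prove that $\delta$ vanishes.

\begin{lemma}\label{lem:sum}
Let $H\subset\ft$ be an affine subspace stable under $W$ and $\gamma$.
Then $E(\pi^{-1}(H/W),\IC_\M;\gamma)$ is the average over $g\in\gamma W$ of
\[ \sum_{F\in\cL^{g}}\Big(E(F^\circ\cap H;g)\,\delta_F(g)+E(F\cap H;g)\,c_F(g)\,q^{\codim F}\det(q-g\mid F)\Big).\]
\end{lemma}
\begin{proof}
Pull back to $\widetilde\M$ and take $W$-invariants.
By Lemma~\ref{lem:local} we obtain the average of $\sum_{F\in\cL^g}E(F^\circ\cap H;g)\,e_F(g)$.
For a fixed $F$, the elements $g$ that stabilize $F$ form a union of cosets of $W_F$, and $E(F^\circ\cap H;g)$ is constant on each coset.
We may therefore replace $e_F(g)$ by $\delta_F(g)+\varphi_F(g)$.
To conclude, expand $\varphi_F(g)$ and use
\[\sum_{F\in\cL^g,\ F\subseteq F'}E(F^\circ\cap H;g)=E(F'\cap H;g).\qedhere\]
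\end{proof}

\begin{lemma}\label{lem:centre}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item If a torus $T'$ with Lie algebra $\ft'$ acts trivially on $N$, then
\[\delta(G\times T',N;(\gamma,\gamma'))=\det(q-\gamma'\mid\ft')\,\delta(G,N;\gamma).\]
\item Let $Z\subset G$ be the central torus with Lie algebra $F_0$.
If $\delta$ vanishes for all symmetries of $(G/Z,N)$, then it vanishes for all symmetries of $(G,N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) the flats are the spaces $F\oplus\ft'$, with fibres $L_F\times T'^\vee$.
The torus $T'^\vee$ is irreducible and $E(T'^\vee;\gamma')=\det(q-\gamma'\mid\ft')$, which gives the claim.

For (ii), fix $\gamma$.
Choose a $\gamma$-stable rational complement to $F_0$ in $\ft$ that contains the coroots.
It is the Cartan subalgebra of a connected normal subgroup $G_1$.
Then $G\to G'=G/Z\times G/G_1$ is an isogeny, and $G/G_1$ is a torus.
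Let $B$ be the kernel of the surjection $\Theta(G')\to\Theta(G)$.
The lifts of $\gamma$ to symmetries of $(G',N)$ form a coset of $B$.
For every flat we have $\M(G_F,N_F)=\M(G'_F,N_F)/B$.
Hence $e_F(\gamma)$ is the average, over these lifts, of the corresponding quantities for $G'$.
By Proposition~\ref{prop:leading} the same is true of $n_F$, and by linearity it is true of $c_F$ and $\delta$.
Now apply (i).
\end{proof}

The next lemma supplies the missing bound.
It adapts to singular varieties the method of \cite{CBV04}, where the purity of a general level of a moment map is deduced from a contracting action on the whole family.

\begin{lemma}\label{lem:weights}
Let $(G,N)$ be conical, let $\nu$ be a nontrivial character of $G$, and put $m=\mathrm{d}\nu\circ\pi$ and $V=m^{-1}(1)$.
Then all weights of $H^\bullet_c(V,\IC_\M)$ are at least $2r-2$.
\end{lemma}
\begin{proof}
The contracting action makes $m$ \'etale locally trivial over $\C^\times$, so $\IC_\M|_V=\IC_V$.
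Let $S\cong\C^\times$ be the group acting with moment map $m$.
It gives a grading $A=\bigoplus_n A_n$, which we index so that $\{m,f\}=nf$ for $f\in A_n$.
Let $U\subset\M$ be the locus where some $f\in A_n$ with $n>0$ is nonzero.
Then $S$ acts on $U$ with finite stabilizers, and
\[ p\colon Q=U/S=\Proj\bigoplus_{n\geq0}A_n\longrightarrow\Spec A_0\]
is projective.

On each leaf, the $S$-fixed points are the critical points of $m$.
So $m$ takes finitely many values on $\M^S$, and by homogeneity it vanishes there.
The orbit of a point outside $U$ has a fixed point in its closure.
It follows that $V\subset U$, and that $V/S$ is an affine variety of dimension $2r-2$.

Take $f\in A_n$ with $n>0$.
The derivation $f^{-1}\{-,f\}$ preserves $A[f^{-1}]_0$, so it is a vector field on the chart $\{f\neq0\}$ of $Q$.
It sends $m$ to the constant $n$, so its flow trivializes $m\colon Q\to\C$ locally in the analytic topology.
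Thus $\IC_Q$ has no vanishing cycles for $m$, and by properness neither does $K=Rp_*\IC_Q$.

Let $o$ be the vertex of $\Spec A_0$.
Since $m$ is homogeneous for a contracting action, the stalk at $o$ of the nearby cycles of $K$ is the cohomology of $K$ on the whole fibre $m=1$.
Therefore the restriction map
\[ \IH^i(Q)=H^i(K_o)\longrightarrow\IH^i(V/S)\]
is an isomorphism, and both groups are pure of weight $i$.
They vanish for $i>2r-2$ because $V/S$ is affine.
By duality, the weights of $\IH^\bullet_c(V/S)$ are at least $2r-2$.

Finally, let $B\subset S$ be a finite subgroup containing all stabilizers of points of $V$.
It acts trivially on $\IH_c^\bullet(V)$, because $S$ is connected, and $V/B\to V/S$ is a principal $\C^\times$-bundle.
The weights of $H^\bullet_c(\C^\times)$ are $0$ and $2$, so the Leray spectral sequence gives the claim.
\end{proof}

\begin{theorem}\label{thm:main}
For every pair $(G,N)$ and every symmetry $\gamma$ we have
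\begin{equation}\label{eq:main}
P(\M;\gamma)=\frac{1}{|W|}\sum_{g\in\gamma W}\ \sum_{F\in\cL^g}c_F(g)\,q^{\codim F}\det(1-qg\mid F).
\end{equation}
If $(G,N)$ is conical, then $\IH^i(\M)=0$ for odd $i$, and \eqref{eq:main} is the graded character $\sum_i\tr(\gamma\mid\IH^{2i}(\M))\,q^i$.
\end{theorem}
\begin{proof}
We prove that $\delta(G,N;\gamma)=0$ by lexicographic induction on $(|\Phi|,\dim N)$, for groups of all ranks at once.
Passing to $G/Z$ does not change these two numbers, so by Lemma~\ref{lem:centre}(ii) we may assume $F_0=0$.
If $r=0$ then $\M$ is a point and $\delta=0$.
Suppose $r>0$, and set
\[ G^+=G\times\C^\times,\qquad N^+=N\oplus\fg\oplus\fg,\]
where $\C^\times$ acts trivially on $N$ and with weight one on both copies of $\fg$.
For a cocharacter $(\lambda,n)$, pairing each root with its opposite gives
\[\Delta(\lambda,n)\geq\sum_\chi|\chi(\lambda)|+\sum_{\alpha\in\Phi}|\alpha(\lambda)|+2r|n|,\]
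where $\chi$ runs over the weights of $N$.
Since $F_0=0$, the pair $(G^+,N^+)$ is conical.
Extend $\gamma$ trivially to the new factor, and let
\[H=\ft\times\{1\},\qquad V=\pi^{-1}(H/W)\subset\M(G^+,N^+).\]
The rank of $G^+$ is $r+1$, so by Lemma~\ref{lem:weights} every exponent of $q$ in $E(V,\IC;\gamma)$ is at least $r$.

We now compute $E(V,\IC;\gamma)$ with Lemma~\ref{lem:sum}.
Only the flats $F$ of $(G^+,N^+)$ that meet $H$ contribute.
For these $E(F\cap H;g)\,q^{\codim F}=q^r$, so all terms involving $c_F$ are divisible by $q^r$.

For the terms involving $\delta_F$, note that the line $F_*=0\times\C$ is a flat, with associated pair $(G\times\C^\times,N)$.
It meets $H$ in one point, so by Lemma~\ref{lem:centre}(i) it contributes $(q-1)\delta(G,N;\gamma)$.
Let $F\neq F_*$ be another flat that meets $H$.
If some root is nonzero on $F$, then $G^+_F$ has fewer roots than $G$.
Otherwise every weight of $\fg\oplus\fg$ equals $1$ on $F\cap H$, so $N^+_F\subseteq N$.
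This inclusion is strict, since the roots and the weights of $N$ vanish simultaneously only on $F_*$.
In both cases $\delta_F=0$ by induction.

Hence every exponent in $(q-1)\delta(G,N;\gamma)$ is at least $r$.
If $\delta(G,N;\gamma)$ were nonzero, its lowest exponent would occur in this product, which contradicts \eqref{eq:degree}.
This completes the induction.

Lemma~\ref{lem:sum} with $H=\ft$ now reads
\[E(\M,\IC;\gamma)=\frac{q^r}{|W|}\sum_{g\in\gamma W}\ \sum_{F\in\cL^g}c_F(g)\det(q-g\mid F),\]
and Poincar\'e duality turns this into \eqref{eq:main}.
In the conical case $\IH^i(\M)$ is pure of weight $i$.
It vanishes for odd $i$ because $P(\M;1)$ contains only integer powers of $q$.
\end{proof}

\section{Comparison with the Orlik-Terao algebra}
Let $X=\M(T,N)$.
Its flats form the subposet $\cL_N\subseteq\cL$ cut out by the weights alone, and we write $c^T_F$ for its coefficients.
Every symmetry of $(G,N)$ is a symmetry of $(T,N)$.
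Let $\mu_\gamma$ be the M\"obius function of $\cL_N^\gamma$, ordered by reverse inclusion.

\begin{lemma}\label{lem:abelian}
For $F\in\cL_N^\gamma$ we have $c^T_F(\gamma)=\mu_\gamma(\ft,F)\det(-\gamma\mid\ft/F)$.
\end{lemma}
\begin{proof}
By the presentation in \cite[Section 4]{BFN18}, the coordinate ring of the zero fibre of $X$ has a basis $x^\lambda$ indexed by cocharacters.
The product $x^\lambda x^{\lambda'}$ is $x^{\lambda+\lambda'}$ if $\lambda$ and $\lambda'$ lie in a common closed chamber of the weight arrangement in $\ft_\R$, and is zero otherwise.
So the components of this fibre correspond to the chambers.

We count the fixed chambers by Zaslavsky's method \cite{Zas75}.
The alternating trace of $\gamma$ on $H^\bullet_c(F_\R)$ is $\det(-\gamma\mid F)$, and for a fixed chamber it is $\det(-\gamma\mid\ft)$.
By M\"obius inversion the number of fixed chambers is
\[\sum_{F\in\cL^\gamma_N}\mu_\gamma(\ft,F)\det(-\gamma\mid\ft/F).\]
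Applying this to each pair $(T,N_F)$ proves the lemma.
\end{proof}

Suppose that $N$ has finite kernel.
The Orlik-Terao algebra $OT(N)$ is generated by the rational functions $1/\chi$ on $\ft$, for the nonzero weights $\chi$.
Let $\overline{OT}(N)$ be its quotient by the canonical linear system of parameters \cite{PS06}.
Braden and Proudfoot \cite{BP09} identify $\overline{OT}(N)$ canonically with $\IH^{2\bullet}(X)$.
For $X$ and $\gamma=1$, Theorem~\ref{thm:main} and Lemma~\ref{lem:abelian} give back the formula of \cite{PW07}.
When the weights are the roots of type $A$ and $\gamma$ is a permutation, they give back the character computed in \cite{Pag23}.

\begin{definition}
For $F\in\cL$, let $K_F$ be the identity component of the kernel of $G_F$ on $N_F$.
The pair $(G,N)$ is \emph{abundant} if $(G_F/K_F,N_F)$ is conical for every flat $F$.
\end{definition}

For any $N$, the pair $(G,N^{\oplus k})$ is abundant when $k>|\Phi|$.
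Indeed, each root $\alpha$ of $G_F/K_F$ is a difference of two weights of $N_F$.
Summing over the weights $\chi$ of $N_F$, we get $|\alpha(\lambda)|\leq\sum_\chi|\chi(\lambda)|$, and so $\Delta(\lambda)\geq(k-|\Phi|)\sum_\chi|\chi(\lambda)|>0$.

\begin{theorem}\label{thm:abundant}
Suppose that $\pi_1(G)$ is torsion free, that $N$ has finite kernel, and that $(G,N)$ is abundant.
Then
\[\IH^{2\bullet}(\M)\simeq\IH^{2\bullet}(X)^W\simeq\overline{OT}(N)^W\]
as graded vector spaces.
Their Poincar\'e polynomial is
\begin{equation}\label{eq:closed}
\frac{1}{|W|}\sum_{w\in W}\ \sum_{F\in\cL_N^w}\mu_w(\ft,F)\det(-qw\mid\ft/F)\det(1-qw\mid F).
\end{equation}
\end{theorem}
\begin{proof}
Set $c^T_F=0$ for $F\notin\cL_N$, and for $F\in\cL^\gamma$ let $d_F(\gamma)$ be the average of $c_F-c_F^T$ over $\gamma W_F$.
Both $(G,N)$ and $(T,N)$ are conical.
By Theorem~\ref{thm:main} and Lemma~\ref{lem:abelian}, it is enough to show that all $d_F(\gamma)$ vanish.

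We prove this by induction on $\codim F$, without the assumption on the kernel.
The other two hypotheses pass to $(G_F,N_F)$.
So we may suppose that $F=F_0$ and that the claim holds for all other flats.
Theorem~\ref{thm:main} then gives
\begin{equation}\label{eq:compare}
P(\M;\gamma)-\frac{1}{|W|}\sum_{g\in\gamma W}P(X;g)=d_{F_0}(\gamma)\,q^{\codim F_0}\det(1-q\gamma\mid F_0).
\end{equation}

If $G$ acts trivially on $N$, then $L_F$ is the spectrum of the homology ring of the affine Grassmannian of $G_F$.
This is a polynomial ring over $\C[\pi_1(G_F)]$, and hence a domain.
So every $n_F$ equals $1$, both for $G$ and for $T$, and $c_F=c^T_F$.

Otherwise let $K=K_{F_0}$.
Choose a connected normal subgroup $G_1\neq 1$, with $\gamma$-stable Cartan subalgebra, such that $K\times G_1\to G$ is an isogeny.
The group $\Theta(G)$ is connected, so it acts trivially on $\IH^\bullet(\M)$.
By Theorem~\ref{thm:BFN}(c) there is a $\gamma$-equivariant isomorphism
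\[\IH^\bullet(\M)\simeq\IH^\bullet(\M(K,0))\otimes\IH^\bullet(\M(G_1,N)).\]
The polynomial $P$ of the first factor has degree at most the rank of $K$, by Theorem~\ref{thm:main}.
That of the second has degree less than the rank of $G_1$, since $(G_1,N)$ is conical.
Hence $\deg P(\M;\gamma)<r$.
The same argument for the maximal tori of $K$ and $G_1$ gives $\deg P(X;g)<r$.
The coefficient of $q^r$ on the right of \eqref{eq:compare} is $\pm d_{F_0}(\gamma)$, which is therefore zero.
\end{proof}

Call a character $\theta$ of $G$ \emph{generic} if it lies in no proper subspace of $\ft^*$ spanned by weights of $N$.
In that case every $\theta$-semistable point of $N\oplus N^*$ is stable.
The \emph{resolved Higgs branch} $Y$ is the quotient by $G$ of the semistable locus in the zero level of the moment map.
It is an orbifold of dimension $2d$, where $d=\dim N-\dim G$.
Symplectic duality matches the top cohomology of $Y$ with the total intersection cohomology of $\M$ \cite{BLPW16,Pro14}.

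\begin{corollary}\label{cor:duality}
Suppose that $\pi_1(G)$ is torsion free.
Let $N=N_0^{\oplus k}$, where $N_0$ has finite kernel and no zero weight, and $k\geq\dim N_0+\dim G$.
If $\theta$ is generic, then
\[\dim\IH^\bullet(\M(G,N))=\dim H^{2d}(Y).\]
\end{corollary}
\begin{proof}
We show that both sides count the $W$-orbits of chambers of the weight arrangement on which $\theta\leq0$.

The pair $(G,N)$ is abundant, so the left side is the value of \eqref{eq:closed} at $q=1$.
On a nonzero flat $F\in\cL_N^w$, the form $\theta$ is nonzero and $w$-invariant, so $\det(1-w\mid F)=0$.
What remains is the average of $c^T_0(w)$.
Repeat the count in Lemma~\ref{lem:abelian} inside the affine hyperplane $\theta=1$.
It shows that exactly $\sum_{F\neq0}c^T_F(w)$ of the $w$-fixed chambers meet this hyperplane.
Thus $c_0^T(w)$ counts the $w$-fixed chambers on which $\theta\leq0$, and Burnside's lemma applies.

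For the right side, the scaling action shows that $Y$ has the cohomology of its core, the projective fibre over the origin of the affine quotient.
For a chamber $C$, let $N_C\subseteq N_0$ be the sum of the weight spaces that are positive on $C$.
Let $P_C$ be its stabilizer, a parabolic subgroup, and put $s=\dim G/P_C$.
Let $\Lambda_C$ be the zero level of the moment map in $N_C^k\times(N_C^\perp)^k$, a vector space of dimension $\dim N$.
By the Hilbert-Mumford criterion, the core is the quotient of the semistable part of $\bigcup_C G\Lambda_C$.

Call $(v,\xi)\in N_C^k\times(N_C^\perp)^k$ \emph{full} if the $v_i$ span $N_C$ and the $\xi_i$ span $N_C^\perp$.
The other pairs have codimension at least $k-\dim N_0+1>s$, so their $G$-saturation has dimension less than $\dim N$.
The equations of $\Lambda_C$ are $\sum_i\langle\xi_i,av_i\rangle=0$ for $a\in\fg/\operatorname{Lie}P_C$.
When the $v_i$ span $N_C$, these are $s$ independent linear conditions on $\xi$.
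So the full pairs in $\Lambda_C$ form a nonempty irreducible set of dimension $\dim N-s$.
Its $G$-saturation has dimension $\dim N$, because the span of the $v_i$ recovers the point of $G/P_C$.
Two such saturations are equal or disjoint.
They are equal exactly when the subspaces $N_C$ are $G$-conjugate, that is, when the chambers are $W$-conjugate.

A cocharacter $\lambda$ of $G$ has a limit on a full pair if and only if
\[(N_0)_{\lambda>0}\subseteq N_C\subseteq(N_0)_{\lambda\geq0}.\]
Such a $\lambda$ lies in $P_C$.
After conjugating it into $T$ within $P_C$, the condition says that $\lambda\in\overline C$.
With the appropriate sign convention for stability, a full pair is therefore semistable if and only if $\theta\leq0$ on $C$; the other convention replaces $C$ by $-C$.
Hence the core has dimension at most $d$, and its $d$-dimensional components are indexed by the orbits in question.
\end{proof}

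\begin{remark}\label{rem:final}
Some hypothesis on the matter is needed in Theorem~\ref{thm:abundant}.
For $G=SL_2$ and $N=(\C^2)^{\oplus k}$ with $k\geq1$, the Coulomb branch is the surface $y^2=x^2z-z^{k-1}$ and $\pi=z$ \cite[Section 6]{BFN18}.
If $k\geq2$ the zero fibre is irreducible and \eqref{eq:main} gives $1$.
If $k=1$ the zero fibre consists of two lines and \eqref{eq:main} gives $1+q$, although the arrangement is unchanged.

In general, $n_F(1)$ is the number of minimal primes of the non-equivariant homology ring $H_*(\cR(G_F,N_F))$.
These numbers cannot be bypassed.
By induction on flats, the coefficients of $q^r$ in \eqref{eq:main} for the pairs $(G_F,N_F)$ determine the averages of $c_F$ over the cosets of $W_F$, and hence every $n_F(\gamma)$.
Computing the equivariant weight polynomials of all Coulomb branches is thus equivalent to counting these components.
A combinatorial rule for the count, valid for every $(G,N)$, remains open.
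\end{remark}

\begin{thebibliography}{BLPW16}

\bibitem[Bel23]{Bel23} G.~Bellamy, \emph{Coulomb branches have symplectic singularities}, Lett. Math. Phys. \textbf{113} (2023).

\bibitem[BF23]{BF23} R.~Bielawski and L.~Foscolo, \emph{Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches}, arXiv:2304.08125.

\bibitem[BFG06]{BFG06} A.~Braverman, M.~Finkelberg, and D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006.

\bibitem[BFN18]{BFN18} A.~Braverman, M.~Finkelberg, and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

\bibitem[BFN19]{BFN19} A.~Braverman, M.~Finkelberg, and H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. \textbf{23} (2019).

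\bibitem[BLPW16]{BLPW16} T.~Braden, A.~Licata, N.~Proudfoot, and B.~Webster, \emph{Quantizations of conical symplectic resolutions II: category $\mathcal O$ and symplectic duality}, Ast\'erisque \textbf{384} (2016).

\bibitem[BP09]{BP09} T.~Braden and N.~Proudfoot, \emph{The hypertoric intersection cohomology ring}, Invent. Math. \textbf{177} (2009).

\bibitem[CBV04]{CBV04} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac-Moody Lie algebras}, with an appendix by H.~Nakajima, Invent. Math. \textbf{155} (2004).

\bibitem[CP25]{CP25} C.~Crowley and N.~Proudfoot, \emph{The geometry of zonotopal algebras II: Orlik-Terao algebras and Schubert varieties}, arXiv:2505.05324.

\bibitem[Jin24]{Jin24} X.~Jin, \emph{Cohomology of the universal centralizers I: the adjoint group case}, arXiv:2411.09041.

\bibitem[Kal06]{Kal06} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

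\bibitem[Keb13]{Keb13} S.~Kebekus, \emph{Pull-back morphisms for reflexive differential forms}, Adv. Math. \textbf{245} (2013).

\bibitem[Lus83]{Lus83} G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque \textbf{101--102} (1983).

\bibitem[Mat00]{Mat00} D.~Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. \textbf{7} (2000).

\bibitem[MPY17]{MPY17} D.~Moseley, N.~Proudfoot, and B.~Young, \emph{The Orlik-Terao algebra and the cohomology of configuration space}, Exp. Math. \textbf{26} (2017).

\bibitem[Nak15]{Nak15} H.~Nakajima, \emph{Questions on provisional Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories}, arXiv:1510.03908.

\bibitem[Ng\^o10]{Ngo10} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{111} (2010).

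\bibitem[Pag23]{Pag23} R.~Pagaria, \emph{The Frobenius character of the Orlik-Terao algebra of type A}, Int. Math. Res. Not. IMRN (2023).

\bibitem[Pro14]{Pro14} N.~Proudfoot, \emph{Hypertoric Poisson homology in degree zero}, Algebr. Geom. \textbf{1} (2014).

\bibitem[PS06]{PS06} N.~Proudfoot and D.~Speyer, \emph{A broken circuit ring}, Beitr\"age Algebra Geom. \textbf{47} (2006).

\bibitem[PW07]{PW07} N.~Proudfoot and B.~Webster, \emph{Intersection cohomology of hypertoric varieties}, J. Algebraic Geom. \textbf{16} (2007).

\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem[Web26]{Web26} B.~Webster, \emph{On the geometry of Coulomb branches}, arXiv:2607.15177.

\bibitem[Zas75]{Zas75} T.~Zaslavsky, \emph{Facing up to arrangements: face-count formulas for partitions of space by hyperplanes}, Mem. Amer. Math. Soc. \textbf{154} (1975).

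\end{thebibliography}

\end{document}
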